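# Second-order Riemann–Roch for big divisors, and Donaldson–Futaki invariants of arbitrary flag ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Odaka's formula computes the Donaldson–Futaki invariant of the blow-up of a flag ideal when the induced polarization is semiample. For normal varieties we remove the semiampleness hypothesis, in every characteristic. The main step is a two-term asymptotic Riemann–Roch theorem for arbitrary big divisors, which is new even for smooth complex varieties. We also prove that special Fujita approximations exist on all normal projective varieties. As applications, K-semistable pairs are log canonical and the Fujita–Li valuative criterion holds, in every dimension and characteristic.

## 1. Introduction

Varieties are integral and projective over an algebraically closed field $k$ of arbitrary characteristic.

Let $Y$ be normal of dimension $d\ge2$. For a Cartier divisor $B$ and a prime divisor $F$, let $\rho_F(B)$ be the rank of $H^0(Y,B)\to H^0(F,B|_F)$. For a $\mathbb Q$-Cartier divisor $D$ and a Weil $\mathbb Q$-divisor $W=\sum w_FF$, put
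$$r_F(D)=\limsup_{mD\text{ Cartier}}\frac{\rho_F(mD)}{m^{d-1}/(d-1)!},\qquad \langle D^{d-1}\rangle\cdot W=\sum_F w_F\,r_F(D).$$
Thus $r_F$ is the restricted volume. For big $D$ and $\mathbb Q$-Cartier $W$, this pairing is the usual positive intersection product. For big semiample $D$, it equals $D^{d-1}\cdot W$. Both facts follow from Proposition 3.1.

### Previous results

Wang [W] and Odaka [O1] gave intersection formulas for the Donaldson–Futaki invariants of ample and semiample test configurations. Odaka also showed that semiample blow-ups of flag ideals suffice to test K-stability.

For complex manifolds, Li [L2] gave a positive intersection formula for the non-Archimedean Mabuchi functional of a model that need not be semiample. That functional is defined by pluripotential theory, not by weights. In [L2, §4] Li raised the question whether $\langle D^{d-1}\rangle\cdot K_Y$ gives the second coefficient of $h^0(mD)$. He noted that it does for nef and big $D$, and doubted that it does in general, in view of [CS].

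Li also conjectured that $\langle D^{d-1}\rangle\cdot K_Y$ is the limit of the corresponding numbers along suitable, "special", Fujita approximations. Trusiani [T] proved this for smooth varieties in characteristic zero. Fang–Han–Xia [FHX] proved the envelope property in all characteristics and, in an appendix, extended the application to the Yau–Tian–Donaldson conjecture to klt varieties.

In characteristic zero, K-semistable pairs with $K_X+\Delta$ $\mathbb Q$-Cartier are log canonical [O2, OX, BHJ], and K-semistability of log Fano pairs has a valuative criterion [F1, L1, FO, BlJ]. Those proofs use the minimal model program. Boucksom–Jonsson [BJ] proved analogues for divisorial stability, also in characteristic zero.

### New results

Let $X$ be normal of dimension $n\ge1$ and let $L$ be an ample Cartier divisor. Write $V=L^n$ and $h^0(mL)=a_0m^n+a_1m^{n-1}+\cdots$. We often omit pullbacks from the notation.

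Let $J=I_0+I_1t+\dots+(t^N)$ be any flag ideal. Let $\mathcal B\to X\times\mathbb P^1$ be its normalized blow-up, with central fibre $\mathcal B_0$ and $J\mathcal O_{\mathcal B}=\mathcal O(-E_J)$. As in [O1], the total weight attached to $m(L-E_J)$ is
$$w(m)=-\dim\frac{H^0(X\times\mathbb A^1,\mathcal O(mL))}{H^0(X\times\mathbb A^1,\overline{J^m}\otimes\mathcal O(mL))},$$
where the bar denotes integral closure. Fix an integer $a>N$ and put $D_J=L-E_J+a\mathcal B_0$.

**Theorem A.** With no positivity assumption on $L-E_J$, there is an expansion $w(m)=b_0m^{n+1}+b_1m^n+o(m^n)$. The Donaldson–Futaki invariant $\operatorname{Fut}(J,L):=b_0a_1-b_1a_0$ equals
$$\frac{-n\,(L^{n-1}\cdot K_X)\operatorname{vol}(D_J)+(n+1)\,V\,\langle D_J^n\rangle\cdot K_{\mathcal B/\mathbb P^1}}{2\,n!\,(n+1)!}.$$
Moreover, $(X,L)$ is K-semistable if and only if $\operatorname{Fut}(J,rL)\ge0$ for all flag ideals $J$ and all integers $r\ge1$.

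When $L-E_J$ is relatively semiample, this is Odaka's formula. In general the section ring need not be finitely generated, and the existence of $b_1$ is part of the assertion. It comes from the next theorem, which answers Li's question affirmatively.

**Theorem B.** Let $D$ be a big Cartier divisor on a normal variety $Y$ of dimension $d\ge 2$. Then, as $m\to\infty$,
$$h^0(Y,mD)=\frac{\operatorname{vol}(D)}{d!}\,m^d-\frac{\langle D^{d-1}\rangle\cdot K_Y}{2\,(d-1)!}\,m^{d-1}+o(m^{d-1}).$$

For such $D$ and $m\gg0$, let $\pi_m:Y_m\to Y$ be the normalized blow-up of the base ideal of $|mD|$. Write
$$\pi_m^*(mD)=M_m+N_m,\qquad P_m=M_m/m,$$
where $N_m$ is the fixed part and $M_m$ is free. Let $F_m$ denote the strict transform of a prime divisor $F\subset Y$.

**Theorem C.** In this setting, $P_m^d\to\operatorname{vol}(D)$ and $P_m^{d-1}\cdot K_{Y_m}\to\langle D^{d-1}\rangle\cdot K_Y$.

This extends Trusiani's theorem to all characteristics and all normal singularities. The divisor $K_Y$ need not be $\mathbb Q$-Cartier.

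For the applications, let $\Delta$ be an effective $\mathbb Q$-divisor on $X$, and allow $L$ to be an ample $\mathbb Q$-divisor. Let $\sigma(X,\Delta;L)$ be the supremum of the real numbers $s$ such that $\mathrm{DF}\ge s\|\cdot\|$ on all normal ample test configurations. Here $\mathrm{DF}$ is the log Donaldson–Futaki invariant and $\|\cdot\|$ is the minimum norm; both are recalled in §6. K-semistability means $\sigma\ge0$, and uniform K-stability means $\sigma>0$.

For a prime divisor $E$ over $X$, put $S(E)=V^{-1}\int_0^\infty\operatorname{vol}(L-xE)\,dx>0$. When $K_X+\Delta$ is $\mathbb Q$-Cartier, $A_{X,\Delta}(E)$ denotes the log discrepancy.

**Theorem D.**

1. Suppose $\sigma(X,\Delta;L)>-\infty$. Let $U\subset X$ be open, let $q\ge1$ be such that $q\Delta$ is integral, and let $0\ne\eta\in H^0(U,q(K_X+\Delta))$. Then the $q$-canonical form $\eta$ has a pole of order at most $q$ along every divisor over $U$. In particular, if $K_X+\Delta$ is $\mathbb Q$-Cartier, then $(X,\Delta)$ is log canonical.
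2. If $(X,\Delta)$ is log canonical and $K_X+\Delta\equiv\lambda L$, then
$$\sigma(X,\Delta;L)=\lambda+\delta,\qquad\text{where }\ \delta=\inf_E\frac{A_{X,\Delta}(E)}{S(E)}.$$

Unlike [O1], we do not treat non-normal varieties. For normal $X$, normal test configurations suffice to test K-semistability.

### Sources of the methods

The plan for Theorem C, namely to bound the discrepancies of the $\pi_m$ by one fixed divisor, is Trusiani's. We replace his Jacobian estimate by global generation of adjoint sheaves, in the style of Keeler [K] and Schwede [S]. Alterations and norms are used for a related purpose in [FHX]. Proposition 3.1 adapts results of [BFJ, ELMNP] to Weil divisors on normal varieties. The Frobenius argument in §5 is analogous to the treatment of Hilbert–Kunz functions in [HMM]. The idea in §7 of destabilizing with a small mass on one valuation comes from [BJ].

## 2. Base loci up to a bounded error

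We use the following standard facts, valid in all characteristics [La, §2.2], [LM], [C1], [C2].

- For big Cartier $D$, we have $h^0(mD)\sim\operatorname{vol}(D)m^d/d!$.
- The volume is birationally invariant, and is continuous and homogeneous on $N^1(Y)_{\mathbb R}$. The function $\operatorname{vol}^{1/d}$ is concave on the big cone.
- For nef $A_1,A_2$, Siu's inequality $\operatorname{vol}(A_1-A_2)\ge A_1^d-dA_1^{d-1}\cdot A_2$ holds.

Multiplication by a section shows that
$$\rho_F(B')>0\ \Longrightarrow\ \rho_F(B)\le\rho_F(B+B').\tag{2.1}$$
So the integers $m$ with $\rho_F(mD)>0$ form a semigroup. Adding bounded elements of this semigroup shows that $r_F(D)$ can be computed along the multiples of any fixed integer. Hence $r_F$ is homogeneous, and it does not decrease when an ample divisor is added. Put
$$r_F^-(D)=\sup\{r_F(D-A):A\text{ an ample }\mathbb Q\text{-divisor}\}.$$
For Cartier divisors $D$ and $B$,
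$$r_F^-(D)>0\ \Longrightarrow\ \rho_F(mD+B)>0\ \text{ for all }m\gg0.\tag{2.2}$$
Indeed, choose $A$ and $q$ with $\rho_F(q(D-A))>0$, and write $m=iq+i'$ with $0\le i'<q$. Then $mD+B-iq(D-A)$ is free for $m\gg0$.

For a valuation $v$, write $v|B|=\min_{B'\in|B|}v(B')$ and $v\|B\|=\inf_m v|mB|/m$. Below, $v$ ranges over divisorial valuations.

**Lemma 2.1.** Let $\Sigma$ be a finite set of prime divisors of $Y$. There are an integer $e\ge1$ and an effective Cartier divisor $\Gamma$ with no component in $\Sigma$ such that, for every big Cartier divisor $B$, the system $|eB+\Gamma|$ is nonempty and
$$v|eB+\Gamma|\le e\,v\|B\|+v(\Gamma)\quad\text{for all }v.$$

*Proof.* By [dJ] there is a generically finite surjection $g:Y'\to Y$ with $Y'$ smooth and projective. Let $e$ be its degree. Take a very ample divisor $H'=K_{Y'}+cA'$, with $A'$ very ample and $c\ge d+1$.

For a big divisor $B'$ on $Y'$, let $\mathfrak a\neq0$ be its asymptotic multiplier ideal in characteristic zero, and its asymptotic test ideal in positive characteristic. Then $\mathfrak a\otimes\mathcal O(B'+H')$ is globally generated, and the base ideal of $|jB'|$ lies in $\mathfrak a^j$ for all $j$. See [La, 11.1.8, 11.2.4, 11.2.13] and [M, Theorem A, Proposition 3.1]. Therefore
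$$v'|B'+H'|\le v'(\mathfrak a)\le v'\|B'\|$$
for every valuation $v'$ on $Y'$.

Choose $H_0$ on $Y$ such that $g_*\mathcal O(-H')\otimes\mathcal O(H_0)$ is globally generated. The map $g$ is finite over the generic points of the members of $\Sigma$. So there are nonzero sections $u$ of $g^*H_0-H'$ and $u'$ of $H'$ that vanish at no point above these generic points.

Since $Y$ is normal, the field norm gives maps $\operatorname{Nm}:H^0(Y',g^*B)\to H^0(Y,eB)$. If $v_i$ are the finitely many extensions of $v$ to $k(Y')$, then $v\circ\operatorname{Nm}=\sum n_iv_i$, with $n_i>0$ and $\sum n_i=e$. Put $\Gamma=\operatorname{div}\operatorname{Nm}(uu')\in|eH_0|$. It has no component in $\Sigma$.

Given $v$, a general section $s$ of $g^*B+H'$ satisfies $v_i(s)\le v_i\|g^*B\|\le v\|B\|$ for all $i$. Hence $v(\operatorname{Nm}(su))\le e\,v\|B\|+v(\Gamma)$. ∎

From here to the end of §5, $D$ is a big Cartier divisor on $Y$.

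**Lemma 2.2.**

(a) Let $\Sigma$ be a finite, possibly empty, set of prime divisors $F$ with $r_F^-(D)>0$. There is an effective Cartier divisor $C_0$ with no component in $\Sigma$ such that, for all $m\gg0$,
$$v|mD|\le m\,v\|D\|+v(C_0)\quad\text{for all }v.$$

(b) We have $P_m^d\to\operatorname{vol}(D)$, and $\liminf P_m^{d-1}\cdot F_m\ge r_F^-(D)$ for every prime divisor $F$.

*Proof.* (a) Take $e$ and $\Gamma$ from Lemma 2.1. By bigness and (2.2), for some $m_0$ there are divisors $\Gamma_i\in|(m_0+i)D-\Gamma|$, for $0\le i<e$, with no component in $\Sigma$. For $m=ej+m_0+i$ with $j\ge1$ we get
$$v|mD|\le v|ejD+\Gamma|+v(\Gamma_i)\le m\,v\|D\|+v(\Gamma+\Gamma_i).$$
Take $C_0=\Gamma+\sum\Gamma_i$.

(b) Let $A$ be an ample $\mathbb Q$-divisor with $D-A$ big, and let $qA$ be Cartier. Take $e$ and $\Gamma$ for $\Sigma=\{F\}$. Let $j$ be the largest multiple of $eq$ with $j\le m$. For $m\gg0$ the divisor $mD-j(D-A)-\Gamma$ is free, so
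$$v|mD|\le j\,v\|D-A\|+v(\Gamma).$$

Choose a section $u$ of $mD-j(D-A)$ whose divisor is at least $\Gamma$ and does not contain $F$. For $s\in H^0(ij(D-A))$ we have $v(su^i)\ge i\,v|mD|$ for all $v$. So $su^i$ defines a section of $iM_m$. If that section vanishes on $F_m$, then $s$ vanishes on $F$. Thus
$$h^0(ij(D-A))\le h^0(Y_m,iM_m),\qquad \rho_F(ij(D-A))\le h^0(F_m,iM_m|_{F_m}).$$

Letting $i\to\infty$ gives $j^d\operatorname{vol}(D-A)\le M_m^d$ and $j^{d-1}r_F(D-A)\le M_m^{d-1}\cdot F_m$. Now let $m\to\infty$ and then $A\to0$, noting that $P_m^d\le\operatorname{vol}(D)$. ∎

## 3. Restricted volumes

**Proposition 3.1.**

1. The volume is differentiable at $D$. For every Cartier divisor $B$,
$$\frac1d\,\frac{\partial}{\partial t}\Big|_{t=0}\operatorname{vol}(D+tB)=\lim_m P_m^{d-1}\cdot\pi_m^*B=\langle D^{d-1}\rangle\cdot B.$$
In particular, $\langle D^{d-1}\rangle\cdot D=\operatorname{vol}(D)$, and the pairing with Weil divisors respects linear equivalence.
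2. For every prime divisor $F$, we have $P_m^{d-1}\cdot F_m\to r_F(D)=r_F^-(D)$.
3. For every Cartier divisor $C$,
$$\sum_{G\ \pi_m\text{-exceptional}}\operatorname{ord}_G(C)\,(P_m^{d-1}\cdot G)\longrightarrow0.$$
4. For every prime divisor $F$ and Cartier divisor $B$,
$$\rho_F(mD+B)=r_F(D)\frac{m^{d-1}}{(d-1)!}+o(m^{d-1}).$$

*Proof.* **Step 1: differentiability.** Choose an ample $A$ with $A-D$ and $A\pm B$ nef. Since $A-P_m$ is pseudoeffective, the mixed intersection numbers of $P_m$, $A$ and $A\pm B$ are bounded independently of $m$. Apply Siu's inequality to $P_m+|t|(A\pm B)$ and $|t|A$. For $|t|\le1$ this gives
$$\operatorname{vol}(D+tB)\ge\operatorname{vol}(P_m+tB)\ge P_m^d+d\,t\,P_m^{d-1}\cdot B-ct^2,$$
with $c$ independent of $m$.

The linear forms $B\mapsto P_m^{d-1}\cdot B$ on $N^1(Y)_{\mathbb R}$ form a bounded sequence. By Lemma 2.2(b), any limit point $\ell$ satisfies
$$\operatorname{vol}(D+tB)\ge\operatorname{vol}(D)+d\,t\,\ell(B)-ct^2.$$
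By concavity of $\operatorname{vol}^{1/d}$, the right derivative at $t=0$ is at most the left derivative. So both equal $d\,\ell(B)$.

Hence the forms converge to a limit $\ell_D$. A concave function with partial derivatives at a point is differentiable there, so the volume is differentiable at $D$. By homogeneity this holds at every big rational class. The gradient of a concave function is continuous on the set where it exists, so $\ell_D$ is continuous in the rational class $D$.

**Step 2: an upper bound for $\ell_D$.** Let $C=\sum c_FF$ be a nonzero effective Cartier divisor, and put $c=\max c_F$. Choose a very ample $H_1$ such that $\mathcal O(H_1+F)$ is globally generated for each component $F$ of $C$. Then $H_1$ has a rational section $u_F$ whose only pole is a simple pole along $F$. Let $h$ be a section of $H_1$ vanishing on no component of $C$, and put $H=cH_1$.

Fix a small rational $t>0$. For sufficiently divisible $i$, put $B_i=i(D-2tH)$. Pass from $0$ to $itC$ by adding one prime divisor at a time. Consider a step from $W$ to $W+F$, and let $j$ be the coefficient of $F$ in $W$. Multiplication by $u_F^jh^{itc-j}$, followed by restriction to $F$, embeds
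$$H^0(B_i-W)/H^0(B_i-W-F)$$
in the image of $H^0(Y,i(D-tH))$ on $F$. Summing over the steps gives
$$h^0(B_i)-h^0(B_i-itC)\le it\sum c_F\,\rho_F(i(D-tH)).$$
Therefore
$$\operatorname{vol}(D-2tH)-\operatorname{vol}(D-2tH-tC)\le d\,t\sum c_F\,r_F^-(D).$$
Divide by $t$ and let $t\to0$. By Step 1, $\ell_D(C)\le\sum c_Fr_F^-(D)$.

**Step 3: proof of (1)–(3).** We have
$$P_m^{d-1}\cdot\pi_m^*C=\sum_F c_F\,(P_m^{d-1}\cdot F_m)+\sum_{G\text{ exceptional}}\operatorname{ord}_G(C)\,(P_m^{d-1}\cdot G).$$
All terms are nonnegative. By Step 2 and Lemma 2.2(b), the second sum tends to $0$, each $P_m^{d-1}\cdot F_m$ tends to $r_F^-(D)$, and
$$\ell_D(C)=\sum c_F\,r_F^-(D).\tag{3.1}$$

By homogeneity, (3.1) holds for all big $\mathbb Q$-Cartier divisors. For ample $A$ and rational $t>0$ we have $r_F^-(D)\le r_F(D)\le r_F^-(D+tA)$. Now (3.1) and the continuity of $\ell_D$ give
$$r_F^-(D)=r_F(D)=\lim_{t\downarrow0}r_F(D+tA).\tag{3.2}$$
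Every prime divisor occurs in some $C$, and every Cartier divisor is a difference of effective Cartier divisors. This proves (1)–(3).

**Step 4: proof of (4).** Fix an ample $A$, a rational $t>0$, and $q$ with $qtA$ Cartier. Let $m'$ be the least multiple of $q$ with $m'\ge m$. Then $m'(D+tA)-(mD+B)$ is free for $m\gg0$. The upper bound follows from (2.1) and (3.2).

For the lower bound, assume $r_F(D)>0$. By (2.2) and (2), for all large $q$ the divisor $N_q$ does not contain $F_q$, and $M_q^{d-1}\cdot F_q>0$. The big free divisor $M_q$ is the pullback of an ample divisor under a birational morphism to a normal variety. This morphism does not contract $F_q$, so it maps $F_q$ birationally onto its image. Serre vanishing on the target gives
$$\rho_F(iqD)\ge\rho_{F_q}(iM_q)=(M_q^{d-1}\cdot F_q)\frac{i^{d-1}}{(d-1)!}+O(i^{d-2}).$$
By (2.2), every large $m$ can be written as $iq+m''$ with $m''$ bounded and $\rho_F(m''D+B)>0$. Apply (2.1), let $m\to\infty$, and then let $q\to\infty$. ∎

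**Proposition 3.2.** For a torsion-free coherent sheaf $\mathcal F$ of rank $r$ on $Y$,
$$h^0(\mathcal F(mD))=r\,h^0(mD)+\big(\langle D^{d-1}\rangle\cdot c_1(\mathcal F)\big)\frac{m^{d-1}}{(d-1)!}+o(m^{d-1}).$$

*Proof.* Let $\mathcal G'\subset\mathcal G$ be torsion-free sheaves of the same rank, and let $W$ be the codimension-one cycle of $\mathcal Q=\mathcal G/\mathcal G'$. We claim that
$$h^0(\mathcal G(mD))-h^0(\mathcal G'(mD))\le\big(\langle D^{d-1}\rangle\cdot W\big)\frac{m^{d-1}}{(d-1)!}+o(m^{d-1}).\tag{3.3}$$
By filtering $\mathcal Q$, we may assume that it is torsion-free of rank one on a subvariety $F$. If $\operatorname{codim}F\ge2$, the left side is $O(m^{d-2})$.

Otherwise $\mathcal G$ is free at the generic point $\xi$ of $F$. So $\mathcal G_\xi\to\mathcal Q_\xi\cong k(F)$ lifts to a map $\mathcal G_\xi\to\mathcal O_{Y,\xi}$. Clear denominators with a section of an ample divisor $B$ that does not vanish at $\xi$. This gives $\psi:\mathcal G\to\mathcal O(B)$. A section $s$ of $\mathcal G(mD)$ with $\psi(s)|_F=0$ has zero image in $\mathcal Q(mD)$. So the left side of (3.3) is at most $\rho_F(mD+B)$, and Proposition 3.1(4) proves the claim.

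For sufficiently ample $H$ there are injections $\mathcal O(-H)^r\to\mathcal F\to\mathcal O(H)^r$. Apply Proposition 3.1(4) to an integral member of $|H|$. It gives
$$h^0(mD\pm H)=h^0(mD)\pm\big(\langle D^{d-1}\rangle\cdot H\big)\frac{m^{d-1}}{(d-1)!}+o(m^{d-1}).$$
The cycle of the cokernel of the composite injection is linearly equivalent to $2rH$. So (3.3) is an equality for the composite, and hence for each of the two injections. The proposition follows. ∎

## 4. Proof of Theorem C

**Lemma 4.1** (cf. [K, S]). Let $M$ be an ample free divisor on a normal variety $Z$ of dimension $d$. Then $\mathcal O(K_Z+(d+1)M)$ is generated by global sections on the smooth locus of $Z$.

*Proof.* It suffices to find a coherent sheaf $\mathcal G$ and a map $\mathcal G\to\omega_Z$, surjective on the smooth locus, such that $H^i(\mathcal G(jM))=0$ for $i>0$ and $1\le j\le d$. Indeed, $\mathcal G((d+1)M)$ is then globally generated by Castelnuovo–Mumford regularity [La, 1.8.5].

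In characteristic zero, take $\mathcal G=f_*\omega_{Z'}$ for a resolution $f:Z'\to Z$, and use Grauert–Riemenschneider and Kawamata–Viehweg vanishing. In characteristic $p$, take $\mathcal G=\mathrm{Fr}^e_*\omega_Z$ with the Frobenius trace map. Then $H^i(\mathcal G(jM))=H^i(\omega_Z(p^ejM))$, which vanishes for $e\gg0$ by Serre vanishing. ∎

Fix a separating transcendence basis $x_1,\dots,x_d$ of $k(Y)$. Use the form $\omega=dx_1\wedge\dots\wedge dx_d$ to define $K_Y$ and all the $K_{Y_m}$.

**Lemma 4.2.** There are Cartier divisors $C_-$ and $C_+$ on $Y$ such that, for all $m\gg0$ and every prime divisor $G\subset Y_m$,
$$\operatorname{ord}_G(C_-)\le\operatorname{ord}_G(\omega)\le\operatorname{ord}_G(C_+).$$

*Proof.* Put $v=\operatorname{ord}_G$. Choose an effective Cartier divisor $C$ with $\operatorname{div}(x_i)+C\ge0$ for all $i$. Writing $dx_i=-x_i^2\,d(1/x_i)$ when $v(x_i)<0$, we get $\operatorname{ord}_G(\omega)\ge-2d\,v(C)$. So we can take $C_-=-2dC$.

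For the upper bound, fix a very ample $H$ on $Y$. Since $D$ is big, there is a Cartier divisor $B\ge K_Y+(d+1)H$ with $B\sim m_1D$ for some $m_1>0$.

The divisor $M_m$ is free and $\pi_m$-ample, so $M_m+H$ is free and ample. By Lemma 4.1 there is $f\in k(Y)^*$ such that
$$\operatorname{div}(f)+K_{Y_m}+(d+1)\big(\pi_m^*(mD+H)-N_m\big)\tag{4.1}$$
is effective and does not contain $G$.

Pushing forward to $Y$ shows that $\operatorname{div}(f)+(d+1)mD+B$ is effective. It belongs to $|((d+1)m+m_1)D|$, so
$$v(f)+(d+1)m\,v(D)+v(B)\ge(d+1)m\,v\|D\|.$$
The coefficient of $G$ in (4.1) is zero, and its coefficient in $N_m$ is $v|mD|$. Hence
$$\operatorname{ord}_G(\omega)\le v(B)-(d+1)v(H)+(d+1)\big(v|mD|-m\,v\|D\|\big).$$
By Lemma 2.2(a), we can take $C_+=B+(d+1)(C_0-H)$. ∎

*Proof of Theorem C.* The first limit is Lemma 2.2(b). For the second, split $P_m^{d-1}\cdot K_{Y_m}$ into the contributions of strict transforms and of exceptional divisors. The first contribution tends to $\langle D^{d-1}\rangle\cdot K_Y$ by Proposition 3.1(2). Since $P_m^{d-1}\cdot G\ge0$ for all $G$, the second tends to $0$ by Lemma 4.2 and Proposition 3.1(3). ∎

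## 5. Proof of Theorem B

Put $\kappa=\langle D^{d-1}\rangle\cdot K_Y/(d-1)!$. We use the following observation twice. For a fixed integer $q\ge2$,
$$y(m)\to y_\infty\ \text{ and }\ y(qm)-y(m)=o(1/m)\quad\Longrightarrow\quad y(m)=y_\infty+o(1/m).\tag{5.1}$$
To see it, sum the differences along $m,qm,q^2m,\dots$.

### Characteristic $p>0$

The sheaf $\mathcal F=\mathrm{Fr}_*\mathcal O_Y$ is torsion-free of rank $p^d$. Frobenius has degree $p^{d-1}$ on each prime divisor, so
$$c_1(\mathrm{Fr}_*\omega_Y)=c_1(\mathcal F)+p^{d-1}K_Y.$$
On the smooth locus, duality gives $\mathrm{Fr}_*\omega_Y\cong\mathcal Hom(\mathcal F,\omega_Y)$, whose first Chern class is $p^dK_Y-c_1(\mathcal F)$. Hence $2c_1(\mathcal F)=p^{d-1}(p-1)K_Y$ in the class group.

By the projection formula and Proposition 3.2,
$$h^0(pmD)=h^0(\mathcal F(mD))=p^dh^0(mD)+\tfrac12p^{d-1}(p-1)\kappa\,m^{d-1}+o(m^{d-1}).$$
So $y(m)=h^0(mD)/m^d+\kappa/(2m)$ satisfies $y(pm)-y(m)=o(1/m)$. Since $y(m)\to\operatorname{vol}(D)/d!$, the theorem follows from (5.1).

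### Characteristic zero

We may assume that $Y$ is smooth. Indeed, passing to a resolution preserves $h^0(mD)$ and the restricted volumes along strict transforms. Along an exceptional divisor $G$ we have $\rho_G(mD)=O(m^{d-2})$, because the image of $G$ has dimension at most $d-2$.

Let $Z_m\to Y_m$ be a resolution, and put
$$h(m)=h^0(Y,K_Y+mD),\qquad Q_m(x)=\chi(Z_m,K_{Z_m}+xM_m)=\sum_{i=0}^dc_i(m)\,x^i.$$

**Claim.** For each fixed integer $x\ge1$, we have $Q_m(x)=h(xm)+o(m^{d-1})$.

*Proof of the claim.* For $m\gg0$ the divisor $M_m$ is nef and big. By Kawamata–Viehweg vanishing, $Q_m(x)$ is the dimension of
$$U_m=H^0(Z_m,K_{Z_m}+xM_m)\subset H^0(Y,B_m),\qquad B_m:=K_Y+xmD.$$
Since $K_{Z_m/Y}\ge0$, the space $U_m$ contains every section $s$ such that $v(s)\ge x\,v|mD|$ for all $v$.

Take $C_0$ as in Lemma 2.2(a). Put $C=xC_0+H$, where $H$ is a general member of a linear system so ample that $C-K_Y$ is free. Suppose that $s\in H^0(B_m)$ has divisor $C+R$ with $R\ge0$. Since $R+(C-K_Y)\sim xmD$ and $C-K_Y$ is free, we have $v(R)\ge xm\,v\|D\|$. Therefore $v(s)\ge x\,v|mD|$. This shows that $H^0(B_m-C)\subset U_m$.

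Repeat the construction, taking for $\Sigma$ the set of components $F$ of $C$ with $r_F(D)>0$. We obtain a second divisor $C'$, independent of $m$, such that
$$H^0(B_m-C')\subset U_m,\qquad \langle D^{d-1}\rangle\cdot\min(C,C')=0.$$
The two subspaces intersect in $H^0(B_m-\max(C,C'))$. Hence
$$h^0(B_m)\ge\dim U_m\ge h^0(B_m-C)+h^0(B_m-C')-h^0(B_m-\max(C,C')).$$
Since $C+C'-\max(C,C')=\min(C,C')$, Proposition 3.2 shows that the right side is $h^0(B_m)+o(m^{d-1})$. This proves the claim.

The claim and Proposition 3.2 give, for each fixed integer $x\ge1$,
$$Q_{2m}(x)-Q_m(2x)=o(m^{d-1}),$$
$$Q_{m+1}(x)-Q_m(x)=\frac{\operatorname{vol}(D)}{(d-1)!}\,m^{d-1}x^d+o(m^{d-1}).$$
Interpolating at $x=1,\dots,d+1$, we obtain
$$c_i(2m)=2^ic_i(m)+o(m^{d-1})\qquad(0\le i\le d),\tag{5.2}$$
$$c_i(m+1)=c_i(m)+o(m^{d-1})\qquad(0\le i<d).\tag{5.3}$$
We now determine each coefficient up to $o(m^{d-1})$.

- For $i=d$, we have $c_d(m)/m^d=P_m^d/d!\to\operatorname{vol}(D)/d!$. By (5.2) and (5.1), $c_d(m)=\operatorname{vol}(D)m^d/d!+o(m^{d-1})$.
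- For $i=d-1$, Riemann–Roch and Theorem C give
$$c_{d-1}(m)=\frac{M_m^{d-1}\cdot K_{Y_m}}{2(d-1)!}=\frac\kappa2\,m^{d-1}+o(m^{d-1}).$$
- For $i\le d-2$, put $z(m)=|c_i(m)|/m^{d-1}$. By (5.2) and (5.3), $z(m)\le\frac12z(\lfloor m/2\rfloor)+o(1)$. So $z$ is bounded, and then $\limsup z\le\frac12\limsup z$. Hence $z(m)\to0$.

The claim with $x=1$ now gives
$$h(m)=\frac{\operatorname{vol}(D)}{d!}m^d+\frac\kappa2\,m^{d-1}+o(m^{d-1}).$$
Finally, $h^0(mD)=h(m)-\kappa m^{d-1}+o(m^{d-1})$ by Proposition 3.2. ∎

**Example.** Irrational behaviour of the kind studied in [CS] is compatible with Theorem B. Let $Y=\mathbb P(\mathcal O(A_0)\oplus\mathcal O(A_1))$ over an abelian surface, with $D=\mathcal O(1)$ and $A_0$ ample. Suppose that $A_x=(1-x)A_0+xA_1$ leaves the nef cone at an irrational $\alpha\in(0,1)$. Put $q(x)=A_x^2$. Then
$$h^0(mD)=\frac{m^2}2\sum_{0\le j<\alpha m}q(j/m)=\frac{m^3}2\int_0^\alpha q(x)\,dx+\frac{q(0)}4m^2+O(m).$$
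The fractional part of $\alpha m$ does not affect the $m^2$ term, because $q(\alpha)=0$. The divisor $-K_Y$ is the sum of the two distinguished sections, whose restricted volumes are $q(0)$ and $0$. This agrees with Theorem B.

## 6. Test configurations and the proof of Theorem A

Let $(X,\Delta;L)$ be as in Theorem D, and put $\bar S=-n\,L^{n-1}\cdot(K_X+\Delta)/V$. Whenever $\mathbb Q$-divisors occur, degrees are taken sufficiently divisible.

A *model* is a pair $(\mathcal X,D)$ of the following kind.

- $\mathcal X$ is a normal variety with a $\mathbb G_m$-equivariant birational morphism to $X\times\mathbb P^1$ that is an isomorphism away from $t=0$.
- $D=L+\Theta$, where $\Theta$ is an effective $\mathbb Q$-Cartier divisor whose support is the whole central fibre $\mathcal X_0$.

Then $D\ge L+\epsilon\mathcal X_0$ for some rational $\epsilon>0$, so $D$ is big. Restricting sections to the fibre $\mathcal X_\infty\sim\mathcal X_0$ shows that $\langle D^n\rangle\cdot\mathcal X_0=V$.

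For a divisor $Z$ on $X$, let $\overline Z$ be the strict transform of $Z\times\mathbb P^1$. Define
$$\mathcal E(D)=\frac{\operatorname{vol}(D)}{(n+1)V},\qquad \|D\|=\mathcal E(D)-\frac{\langle D^n\rangle\cdot\Theta}V,$$
$$\mathrm{DF}(D)=\frac{\langle D^n\rangle\cdot(K_{\mathcal X/\mathbb P^1}+\overline\Delta)}V+\bar S\,\mathcal E(D).$$

For semiample $D$, these are the usual energy, the minimum norm $I^{\rm NA}-J^{\rm NA}\ge0$, and the log Donaldson–Futaki invariant [BHJ, §§3, 7]. The last two are unchanged by pullback and by adding multiples of $\mathcal X_0$. Every normal ample test configuration becomes a semiample model after these operations. Conversely, every semiample model is the pullback of a normal ample test configuration. So $\sigma$ may be computed on semiample models.

**Proposition 6.1.** For every model $(\mathcal X,D)$ there are semiample models $(\mathcal X_m,P_m)$ with $\mathrm{DF}(P_m)\to\mathrm{DF}(D)$ and $\|P_m\|\to\|D\|$. Hence, for any real $s$, the inequality $\mathrm{DF}\ge s\|\cdot\|$ holds on all normal ample test configurations if and only if it holds on all models.

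*Proof.* Take the normalized blow-ups of the base ideals of $|mD|$. These ideals are $\mathbb G_m$-invariant. Since $m(L+\epsilon\mathcal X_0)$ is free, they are cosupported on $\mathcal X_0$, and $N_m\le m\,\pi_m^*(\Theta-\epsilon\mathcal X_0)$. So each $(\mathcal X_m,P_m)$ is a semiample model.

Write $\Theta=D-L$ and $K_{\mathcal X/\mathbb P^1}\sim K_{\mathcal X}+2\mathcal X_0$, and similarly on $\mathcal X_m$. Then every term in the definitions converges, by Theorem C and Proposition 3.1. ∎

*Proof of Theorem A.* Here $\Delta=0$, and $(\mathcal B,D_J)$ is a model. Multiplication by $t^{am}$ identifies $H^0(\mathcal B,mD_J)$ with the sections of $\overline{J^m}\otimes\mathcal O(mL)$ of degree at most $am$ in $t$. Since $t^{Nm}\in J^m$, we get
$$h^0(\mathcal B,mD_J)=(am+1)\,h^0(X,mL)+w(m).$$
Theorem B and the equality $\langle D_J^n\rangle\cdot\mathcal B_0=V$ give the expansion of $w(m)$, with
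$$b_0=\frac{\operatorname{vol}(D_J)}{(n+1)!}-a\,a_0,\qquad b_1=-\frac{\langle D_J^n\rangle\cdot K_{\mathcal B/\mathbb P^1}}{2\,n!}-a\,a_1.$$
Substituting $a_0=V/n!$ and $a_1=-L^{n-1}\cdot K_X/(2(n-1)!)$ gives the stated formula. Equivalently, $\operatorname{Fut}(J,L)=\frac12a_0^2\,\mathrm{DF}(D_J)$.

The invariant $\mathrm{DF}$ is unchanged when $L$ and $D$ are scaled together. So, by Proposition 6.1, K-semistability implies $\operatorname{Fut}(J,rL)\ge0$ for all $J$ and $r$.

Conversely, as in [O1], let $(\mathcal X,D)$ be a model with $rD$ free and $r$ sufficiently divisible. On $X\times\mathbb A^1$, the sections of $rD$ generate $t^{-c}J\otimes\mathcal O(rL)$ for some integer $c$ and some flag ideal $J$. Then $rD$ and $rL-E_J+c\mathcal B_0$ are free and have the same pullback to a common model. So $\mathrm{DF}(D)$ is a positive multiple of $\operatorname{Fut}(J,rL)$. ∎

## 7. Proof of Theorem D

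### The formula in terms of valuations

Let $(\mathcal X,D)$ be a model. Write $\mathcal X_0=\sum b_FF$ and $\Theta=\sum b_F\theta_FF$. Let $v_F$ be the restriction of $b_F^{-1}\operatorname{ord}_F$ to $k(X)$. By [BHJ, §4], $v_F$ is either trivial or a positive rational multiple of some $\operatorname{ord}_E$, and
$$b_F^{-1}\operatorname{ord}_F\Big(\sum f_jt^j\Big)=\min_j\,\big(v_F(f_j)+j\big).\tag{7.1}$$
The trivial valuation corresponds to the strict transform $F_0$ of $X\times\{0\}$. It follows that
$$H^0(\mathcal X,mD)=\bigoplus_{j\ge0}t^{-j}\,\{s\in H^0(X,mL):v_F(s)\ge j-m\theta_F\text{ for all }F\}.\tag{7.2}$$

Let $\eta$ be a nonzero rational $q$-canonical form on $X$. Put
$$Z=\tfrac1q\operatorname{div}(\eta)+\Delta,\qquad A_\eta(E)=1+\tfrac1q\operatorname{ord}_E(\eta).$$
Extend $A_\eta$, $A_{X,\Delta}$ and $S$ homogeneously to multiples of $\operatorname{ord}_E$, and by $0$ to the trivial valuation.

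The $q$-canonical form $\eta\otimes(dt/t)^{\otimes q}$ has order $q(b_FA_\eta(v_F)-1)$ along $F$. This is clear for $F_0$. For other $F$, let $z$ be a local equation of $E$. By (7.1), $\operatorname{ord}_F$ is monomial in $(z,t)$ at the generic point of $E\times\{0\}$. The order is then computed by a unimodular monomial change of coordinates. Such a change preserves $\frac{dz}z\wedge\frac{dt}t$ up to sign, in every characteristic.

Since $K_{\mathcal X/\mathbb P^1}\sim K_{\mathcal X}+\mathcal X_0+\mathcal X_\infty$, we obtain
$$V\,\mathrm{DF}(D)=\sum_F\big(b_FA_\eta(v_F)+b_F-1\big)\,r_F(D)+\langle D^n\rangle\cdot\overline Z+\bar S\,V\mathcal E(D).\tag{7.3}$$

Suppose now that $K_X+\Delta$ is $\mathbb Q$-Cartier and $K_X+\Delta\equiv\lambda L$. The pullback of $Z$ is $\overline Z+\sum b_Fv_F(Z)F$, and $A_{X,\Delta}(v)=A_\eta(v)-v(Z)$. Also $\bar S=-n\lambda$ and $\langle D^n\rangle\cdot L=(n+1)V\mathcal E(D)-\langle D^n\rangle\cdot\Theta$. So in this case (7.3) becomes
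$$\mathrm{DF}(D)=\frac1V\sum_F\big(b_FA_{X,\Delta}(v_F)+b_F-1\big)\,r_F(D)+\lambda\|D\|.\tag{7.4}$$

### The model attached to one divisor

Fix a prime divisor $E$ on a normal birational model of $X$. Put $v=\operatorname{ord}_E$ and
$$g(x)=\operatorname{vol}(L-xE)=\lim_m\frac{n!}{m^n}\dim\{s\in H^0(mL):v(s)\ge mx\}.$$
The limit exists, as it does for every graded linear series on a variety [C1].

Intersecting with an ample class on the model containing $E$ gives a constant $c>0$ such that $v(s)\le cj$ for all nonzero $s\in H^0(jL)$. So $g(x)=0$ for $x>c$. We also have
$$g(\tau)<V\quad\text{for every }\tau>0.\tag{7.5}$$
To see this, take a rational $\alpha$ with $0<\alpha<\min(1,\tau/c)$, and a section $h$ of $(1-\alpha)mL$ with $v(h)=0$. The space $h\cdot H^0(\alpha mL)$ meets $\{v\ge m\tau\}$ only in $0$. Hence $g(\tau)\le(1-\alpha^n)V$.

**Lemma 7.1.** For each rational $\tau>0$ there is a model $(\mathcal X,D_\tau)$ with the following properties. Its central fibre has a component $F_1$ with $b_{F_1}=1$ and $v_{F_1}=v$. We have $\theta_{F_0}=1+\tau$, $\theta_{F_1}=1$, and
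$$\mathcal E(D_\tau)=1+\frac1V\int_0^\tau g(x)\,dx,\qquad r_{F_0}(D_\tau)=g(\tau),\qquad r_{F_1}(D_\tau)=V-g(\tau).$$
All other components $F$ of $\mathcal X_0$ have $r_F(D_\tau)=0$.

*Proof.* The valuation $\tilde v(\sum f_jt^j)=\min(v(f_j)+j)$ is divisorial on $X\times\mathbb A^1$. Choose functions $u_0,\dots,u_n$, regular at its centre and with a common value $l>0$, such that the residues of $u_1/u_0,\dots,u_n/u_0$ are algebraically independent. Let $\mathcal X'$ be the normalized blow-up of $X\times\mathbb P^1$ along the flag ideal $\{\tilde v\ge l\}$. The ratios $u_i/u_0$ are regular at the centre of $\tilde v$ on $\mathcal X'$. So this centre is a divisor $F_1$, and $\operatorname{ord}_{F_1}=\tilde v$.

Put $W=\mathcal X'_0-F_1$ and $I=\mathcal O_{\mathcal X'}(-W)$. Let $\mathcal X$ be the normalized blow-up of $I$, and write $I\mathcal O_{\mathcal X}=\mathcal O(-\Xi)$. The effective Cartier divisor $\Xi$ has coefficient $1$ along $F_0$ and coefficient $0$ along $F_1$. Define
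$$D_\tau=L+\mathcal X_0+\tau\,\Xi.$$

Let $f$ be a rational section of $mL$ on $\mathcal X$ that is regular away from $\mathcal X_0$. Suppose that $\operatorname{ord}_{F_0}f\ge-m(1+\tau)$ and $\operatorname{ord}_{F_1}f\ge-m$. The first condition says that $t^{m(1+\tau)}f$ is regular on $X\times\mathbb A^1$. Together with the second, it gives $\operatorname{div}(t^mf)\ge-m\tau W$ on $\mathcal X'$ over $\mathbb A^1$. By normality, $t^mf\cdot I^{m\tau}$ consists of regular sections there. Hence $f\in H^0(\mathcal X,mD_\tau)$.

So only $F_0$ and $F_1$ impose conditions in (7.2). For any other component $F$ we get $H^0(mD_\tau+F)=H^0(mD_\tau)$, and Proposition 3.2 gives $r_F(D_\tau)=0$. By (7.2) and dominated convergence,
$$\operatorname{vol}(D_\tau)=(n+1)\Big(V+\int_0^\tau g(x)\,dx\Big).$$
By continuity this holds for all real $\tau>0$.

At rational $\tau$, Proposition 3.1(1) shows that the left side has derivative $(n+1)\langle D_\tau^n\rangle\cdot\Xi=(n+1)\,r_{F_0}(D_\tau)$. Since $g$ is monotone, this forces $r_{F_0}(D_\tau)=g(\tau)$. Finally, $r_{F_0}(D_\tau)+r_{F_1}(D_\tau)=\langle D_\tau^n\rangle\cdot\mathcal X_0=V$. ∎

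### Proof of Theorem D(1)

Suppose that the centre of $E$ meets $U$ and that $A_\eta(E)<0$. The divisor $Z$ is effective on $U$. So there is an effective Cartier divisor $H\sim c'L$, for some $c'>0$, such that $Z+H\ge0$ and $H$ does not contain the centre of $E$.

Take $D=D_\tau$. Put $T=1+\tau$ and $\mu=V-g(\tau)$, which is positive by (7.5). In what follows, implied constants do not depend on $\tau$. Since $0\le\int_0^\tau(V-g)\le\tau\mu$, Lemma 7.1 gives
$$V\mathcal E(D)=TV+O(\tau\mu),\qquad \langle D^n\rangle\cdot\Theta=TV-\tau\mu.$$
Consequently,
$$\|D\|=O(\tau\mu),\qquad \langle D^n\rangle\cdot L=nTV+O(\tau\mu).$$
The pullback of $H$ contains neither $F_0$ nor $F_1$. Therefore
$$\langle D^n\rangle\cdot\overline H=c'\,\langle D^n\rangle\cdot L=nT\,(L^{n-1}\cdot H)+O(\tau\mu).$$

In (7.2), only the indices $j\le mT$ occur. So for every prime divisor $\Gamma\subset X$ we have $\rho_{\overline\Gamma}(mD)\le(mT+1)\,h^0(\Gamma,mL|_\Gamma)$. This gives $r_{\overline\Gamma}(D)\le nT\,(L^{n-1}\cdot\Gamma)$. Apply this to the components of the effective divisor $Z+H$, and subtract the formula for $\overline H$:
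$$\langle D^n\rangle\cdot\overline Z\le nT\,(L^{n-1}\cdot Z)+O(\tau\mu)=-\bar S\,TV+O(\tau\mu).$$

Substituting in (7.3), we find for any fixed real $s$ that
$$V\big(\mathrm{DF}(D_\tau)-s\|D_\tau\|\big)\le\mu\,\big(A_\eta(E)+O(\tau)\big).$$
The right side is negative for small $\tau$. By Proposition 6.1, $\sigma=-\infty$, which is a contradiction. Hence $\operatorname{ord}_E(\eta)\ge-q$.

If $K_X+\Delta$ is $\mathbb Q$-Cartier, take for $\eta$ a local generator of $\mathcal O(q(K_X+\Delta))$ near the generic point of the centre of $E$. Then $A_{X,\Delta}(E)=A_\eta(E)\ge0$. ∎

### Proof of Theorem D(2)

Given $E$, choose $\tau$ so large that $g(\tau)=0$. Lemma 7.1 and (7.4) give
$$\|D_\tau\|=S(E),\qquad \mathrm{DF}(D_\tau)=A_{X,\Delta}(E)+\lambda S(E).$$
By Proposition 6.1, $\sigma\le\lambda+\delta$.

Conversely, let $(\mathcal X,D)$ be any model. The numbers $\mu_F=b_Fr_F(D)/V$ are nonnegative and sum to $1$. Keeping only the condition at $F$ in (7.2) gives $\mathcal E(D)\le\theta_F+S(v_F)$. Averaging with the weights $\mu_F$ gives $\|D\|\le\sum\mu_FS(v_F)$. Since $\delta\ge0$ and $b_F\ge1$, formula (7.4) yields
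$$\mathrm{DF}(D)\ge\delta\sum_F\mu_FS(v_F)+\lambda\|D\|\ge(\delta+\lambda)\|D\|.\qquad∎$$

**Corollary 7.2.** In any characteristic, let $X$ be normal and $K_X+\Delta$ be $\mathbb Q$-Cartier.

1. If $K_X+\Delta\equiv\lambda L$ with $\lambda\ge0$, then $(X,\Delta;L)$ is K-semistable if and only if $(X,\Delta)$ is log canonical.
2. If $L=-(K_X+\Delta)$ is ample, then $(X,\Delta;L)$ is K-semistable if and only if $A_{X,\Delta}(E)\ge S(E)$ for all $E$. In that case $(X,\Delta)$ is klt and $L^n\le(n+1)^n$. It is uniformly K-stable if and only if $\delta>1$.

*Proof.* Everything except the volume bound is immediate from Theorem D. For the bound we follow Fujita [F2]. Let $E$ be the divisor obtained by blowing up a smooth point outside $\operatorname{Supp}\Delta$. Then $A_{X,\Delta}(E)=n$ and $g(x)\ge V-x^n$. So $n\ge S(E)\ge\frac n{n+1}V^{1/n}$. ∎
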